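\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\bf Local non-uniqueness of entropy solutions of the Einstein--Euler equations at shock waves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}

\bigskip

This paper shows that the entropy inequality does not determine the evolution of a self-gravitating relativistic ideal gas once a shock is present. First, the shock is split into three waves with two intermediate states, on the pattern of the HLLC Riemann solver. For suitable wave positions, both intermediate states are proved to be interior averages of physical states with a common pressure. Then these averages are realized by convex integration, with the metric serving as the potential of the oscillations. It follows that, for every adiabatic index $\Gamma\in(1,2]$, a piecewise smooth solution can be changed in an arbitrarily small neighborhood of any point of any shock into infinitely many pairwise non-isometric entropy solutions. Their metrics lie in $W^{2,q}_{\rm loc}$ for all $q<\infty$ and have locally bounded Ricci curvature. If $\Gamma\le4/3$, and under an explicit condition on the shock otherwise, the new solutions also satisfy the entropy inequalities for all nondecreasing concave functions of the specific entropy. The same results hold in special relativistic hydrodynamics. Finally, examples are given with and without gravity.

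\section{Introduction}

The subject of this paper is the uniqueness of weak solutions of the Einstein--Euler equations. On a time-oriented four-dimensional spacetime $(M,g)$ of signature $(-,+,+,+)$, and in units $c=8\pi G=1$, the equations read
\begin{equation}\label{EE}
G^{\mu\nu}(g)=T^{\mu\nu},\qquad \nabla_\mu N^\mu=0,
\end{equation}
where $G(g)$ is the Einstein tensor and
\begin{equation}\label{NT}
N^\mu=\rho u^\mu,\qquad T^{\mu\nu}=\rho h\,u^\mu u^\nu+p\,g^{\mu\nu}.
\end{equation}
Here $\rho>0$ is the rest-mass density, $p>0$ is the pressure, and the four-velocity $u$ is a future-directed unit timelike vector. The gas is ideal with adiabatic index $\Gamma\in(1,2]$, so its specific enthalpy and specific entropy are
\begin{equation}\label{EOS}
h=1+a\frac p\rho,\qquad s=\log\frac{p}{\rho^\Gamma},\qquad a=\frac{\Gamma}{\Gamma-1}.
\end{equation}
In terms of $p$ and $s$ one has $h(p,s)=1+a\,p^{1-1/\Gamma}e^{s/\Gamma}$. The Bianchi identity gives $\nabla_\mu T^{\mu\nu}=0$. If gravity is neglected, $g$ is the Minkowski metric and \eqref{EE} is replaced with the special relativistic hydrodynamic (RHD) equations
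\begin{equation}\label{RHD}
\nabla_\mu T^{\mu\nu}=0,\qquad\nabla_\mu N^\mu=0 .
\end{equation}

By a \emph{weak solution} we mean a metric $g$ that lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$, together with measurable fields such that $\log\rho$, $\log p$ and $u$ are locally bounded, which satisfy the equations in the sense of distributions. Such a metric is $C^1$, its curvature is a function, and the Einstein equations hold almost everywhere. An \emph{entropy solution} is a weak solution that also satisfies
\begin{equation}\label{ent}
\nabla_\mu\big(Z(s)N^\mu\big)\ge0
\end{equation}
with $Z(s)=s$. A more restrictive notion requires \eqref{ent} for all nondecreasing concave $Z$. It contains the minimum entropy principle.

For smooth solutions, local existence goes back to Choquet-Bruhat \cite{CB}, and determinism takes the form of uniqueness up to isometry \cite{CBG}. Smooth flows break down in finite time, both without gravity \cite{Chr} and with it \cite{RS}, so shocks have to be admitted. Their jump conditions were studied in \cite{Taub,Isr,Tho}. Weak solutions of the Einstein--Euler equations have been constructed for barotropic fluids under symmetry assumptions, by matching metrics across a shock \cite{ST}, by the Glimm scheme \cite{GT,BLSS}, and by compensated compactness \cite{LR}.

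For Newtonian gases in several dimensions, De Lellis and Sz\'ekelyhidi \cite{DS1,DS2} showed by convex integration that entropy solutions need not be unique. Chiodaroli, De Lellis and Kreml \cite{CDK} obtained the same conclusion for certain Riemann data. It is now known for every Riemann problem that produces a shock, for the isentropic system \cite{KM} and for the full system with $\Gamma<3$ \cite{AKKMM,KKMM}; see also \cite{Mar}. Recent results concern isentropic vortex sheets \cite{KS,Hor} and dense sets of initial data \cite{BM}.

To our knowledge, it has remained open whether entropy solutions of \eqref{EE} with shocks are unique up to isometry, and we know of no published counterpart of \cite{KKMM} even for \eqref{RHD}. The Newtonian constructions for shocks do not carry over. They change the flow in unbounded wedges that start on the initial plane, and they use the tangential stress as a free parameter. With gravity, every component of $T$ is a source for the metric, so a change in the mean stress affects the whole future light cone, including the shock itself.

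The aim of this paper is to answer the question in the negative, at every point of every piecewise smooth shock and with no symmetry or smallness assumption. Theorem \ref{main} gives infinitely many pairwise non-isometric entropy solutions that agree with the given one outside an arbitrarily small compact set. They therefore have the same past and the same future. Compared with \cite{KKMM}, the shock may be curved, the modification has compact support in space and time, and the gravitational field is included.

The starting point is the analysis of the relativistic HLLC solver \cite{MB} by Ling, Duan and Tang \cite{LDT}. There the two intermediate states of a three-wave pattern are fixed by conservation, and their fluxes are not the physical fluxes of those states. The states are nevertheless shown to lie in a convex admissible set when the wave speeds are chosen suitably. The Lagrangian schemes of \cite{LDT} also rest on the fact that only the pressure contributes to the flux through a surface moving with the fluid. We use both ideas. First, we prove a stronger kind of admissibility: each intermediate state, together with all its fluxes, is an interior average of physical states with a common pressure. Next, since any two such states can be joined by a contact discontinuity, we realize the average by an exact solution.

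The second step uses the Baire category method of \cite{Kir,DS1}. The role of states with equal pressure in convex integration for gases appears in \cite{Mar}, and two-density mixtures were used for incompressible flows in \cite{GKS}. Changing curvature by rapid oscillations of the metric is familiar from \cite{Loh,Bur,HL}. Our bound on the second derivatives of the metric uses a concave function of the type introduced by Burkholder \cite{Bkh}.

The rest of the paper is arranged as follows. Section \ref{sec2} constructs the intermediate states and proves their admissibility. Section \ref{sec3} inserts them into a curved spacetime and proves the main theorem. Section \ref{sec4} contains examples, and Section \ref{sec5} the conclusions. Two lemmas are proved in the appendices.

\section{Intermediate states of a shock layer}\label{sec2}

This section is purely algebraic, and $g=\mathrm{diag}(-1,1,1,1)$ throughout. For a state $z=(\rho,p,u)$, let $S=sN$ and write
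\[
Y(z)=(N,T)\in\R^{14},\qquad A(z)=(N,S,T)\in\R^{18}.
\]
By \eqref{NT} and \eqref{EOS}, $Y$ is linear in $(\rho,p)$:
\begin{equation}\label{lin}
Y(z)=\rho\,(u,\;u\otimes u)+p\,(0,\;a\,u\otimes u+g^{-1}).
\end{equation}
A point of $\R^{18}$ is called \emph{strongly admissible with entropies $s',s''$} if it lies in the interior of $\conv A(K)$, where $K$ is a finite set of states that have a common pressure and whose entropies belong to $\{s',s''\}$.

Let $z^-$ and $z^+$ be the states ahead of and behind a shock located at $x^1=0$. This means that
\begin{equation}\label{RH}
N^1(z^-)=N^1(z^+)=j>0,\qquad T^{\mu1}(z^-)=T^{\mu1}(z^+),\qquad s^-<s^+ .
\end{equation}
If $u^-=u^+$, the first two conditions would give $\rho^-=\rho^+$ and $p^-=p^+$, contrary to the third. Hence the relative Lorentz factor $W=-g(u^-,u^+)$ exceeds $1$. Noting that $\Gamma\le4/3$ is equivalent to $a\ge4$, define
\begin{equation}\label{hstar}
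h_*=\begin{cases}+\infty,&\Gamma\le4/3,\\[1mm]
\max\Big\{\dfrac{3}{2(4-a)},\ \dfrac{(W+1)h^-}{2}\Big\},&\Gamma>4/3.\end{cases}
\end{equation}
Since $h_*>1$ and $h(p^+,s)\to1$ as $s\to-\infty$, one can fix $s_0$ with
\begin{equation}\label{s0}
s_0<s^+,\qquad h(p^+,s_0)<h_* .
\end{equation}
The number $s_0$ can be taken larger than $s^-$ exactly when
\begin{equation}\label{cond}
h(p^+,s^-)<h_* .
\end{equation}

\subsection{Admissible directions}

Write $Y^\pm=Y(z^\pm)$, $\Delta T=T(z^-)-T(z^+)$ and $e=(1,0,0,0)$. Let $\chi=1$ if $\Gamma\le4/3$ and $\chi=-1$ otherwise. The intermediate states will be built from the two directions
\[
X_1=Y^--Y^+,\qquad X_2=(\chi e,0).
\]
In both of them the components $N^1$ and $T^{\mu1}$ vanish.

\begin{lemma}\label{lemA}
Let $1<h_1<h^+<h_2$ and $h_1<h_*$, and let $\mathcal K$ be the convex cone generated by the vectors $Y(z)$ with $h_1\le h\le h_2$. If a linear functional $\ell\ne0$ is nonnegative on $\mathcal K$ and $\ell(Y^+)=0$, then $\ell(X_1)>0$ and $\ell(X_2)>0$.
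\end{lemma}
\noindent The proof is deferred to Appendix \ref{appA}.

For $s>s^+$, define $c\in(0,1)$ and $\bar s(s)$ by
\begin{equation}\label{sbar}
c\,e^{s_0/\Gamma}+(1-c)e^{s/\Gamma}=e^{s^+/\Gamma},\qquad \bar s(s)=c\,s_0+(1-c)s .
\end{equation}
At fixed pressure the specific volume is proportional to $e^{s/\Gamma}$. So $\bar s(s)$ is the mean entropy per unit mass of the mixture of two gases with entropies $s_0$ and $s$ that has pressure $p^+$ and density $\rho^+$. It is also the value at $e^{s^+/\Gamma}$ of a chord of the strictly concave function $\Gamma\log$. Therefore $s_0<\bar s(s)<s^+$, the function $\bar s$ is strictly decreasing, and $\bar s(s)\to s^+$ as $s\downarrow s^+$.

\begin{lemma}\label{lemB}
Let $s>s^+$, $X\in\{X_1,X_2\}$ and $\varepsilon>0$. There are $t_1>0$ and a neighborhood $\mathcal V$ of $X$ with the following property. If $0<t<t_1$, $X'\in\mathcal V$ and $(N,T)=Y^++tX'$, then there is a vector $S$ such that $(N,S,T)$ is strongly admissible with entropies $s_0,s$, and $|S-\bar s(s)N(z^+)|<\varepsilon$.
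\end{lemma}

\begin{proof}
(i) Choose $h_1,h_2$ with
\begin{equation}\label{h12}
h(p^+,s_0)<h_1<\min(h^+,h_*),\qquad h^+<h_2<h(p^+,s),
\end{equation}
and let $\mathcal K$ be as in Lemma \ref{lemA}. The cone $\mathcal K$ has interior points, since otherwise that lemma would apply to both $\ell$ and $-\ell$ for some $\ell$. The ray $\{Y^++tX:t>0\}$ meets the interior. If it did not, separation would give $\ell\ne0$ with $\ell\ge0$ on $\mathcal K$ and $\ell\le0$ on the ray. Then $\ell(Y^+)=0$ and $\ell(X)\le0$, contradicting Lemma \ref{lemA}. Fix $t_0>0$ such that $Y^++t_0X$ is interior.

(ii) The $14$ functions $u^\mu$ and $u^\mu u^\nu$ $(\mu\le\nu)$ are linearly independent on the unit hyperboloid, because $\sqrt{-g(u,u)}$ is not a rational function of $u$. Choose velocities $u_1,\dots,u_{14}$ on which they are still independent, and put $z_i=(\rho^+,p^+,u_i)$. For small $\lambda_0>0$, the point $Y^++t_0X-\lambda_0\sum_{i\le14}Y(z_i)$ lies in the interior of a simplex with vertices in $\mathcal K$. Hence the list can be extended to states $z_1,\dots,z_n$ with enthalpies in $[h_1,h_2]$ such that, for all $X'$ in a neighborhood $\mathcal V$ of $X$,
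\[
Y^++t_0X'=\sum_{i=1}^n\lambda_iY(z_i),\qquad 0\le\lambda_i\le C,\qquad\lambda_1,\dots,\lambda_{14}>0 .
\]
With $z_0=z^+$, $\mu_0=1-t/t_0$ and $\mu_i=t\lambda_i/t_0$, this gives $Y^++tX'=\sum_{i=0}^n\mu_iY(z_i)$.

(iii) Set $p=\sum\mu_ip_i=p^++O(t)$ and $\alpha_i=\mu_ip_i/p$, so that $\sum\alpha_i=1$. Let $\hat z_i=(\rho_ip/p_i,\,p,\,u_i)$, which has the same enthalpy as $z_i$. By \eqref{lin},
\[
Y^++tX'=\sum_{i=0}^n\alpha_iY(\hat z_i).
\]
For small $t$, \eqref{h12} shows that the density of $\hat z_i$ lies strictly between the densities $\rho'$ and $\rho''$ that correspond to $(p,s_0)$ and $(p,s)$. By \eqref{lin} again, $Y(\hat z_i)$ is a combination, with positive weights of sum one, of $Y(\rho',p,u_i)$ and $Y(\rho'',p,u_i)$. Thus $Y^++tX'$ is an average of $Y$, with positive weights, over a finite set $K$ of states with pressure $p$ and entropies $s_0,s$. Let $S$ be the same average of $S(z)$. Since $\alpha_0=1-O(t)$ and $\hat z_0=z^++O(t)$, one has $S=\bar s(s)N(z^+)+O(t)$, uniformly for $X'\in\mathcal V$.

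(iv) It remains to show that $A(K)$ lies in no affine hyperplane, for then an average with positive weights is an interior point of $\conv A(K)$. Suppose that $\alpha_\mu N^\mu+\alpha'_\mu S^\mu+\beta_{\mu\nu}T^{\mu\nu}$ is constant on $K$, with $\beta$ symmetric. Then there is a constant $C_1$ such that
\[
\rho\,(\alpha+\sigma\alpha')\cdot u_i+\big((\rho+ap)\beta+C_1g\big)(u_i,u_i)=0,\qquad i=1,\dots,14,
\]
for both $(\rho,\sigma)=(\rho',s_0)$ and $(\rho,\sigma)=(\rho'',s)$. By the choice of the $u_i$, it follows that $\alpha+\sigma\alpha'=0$ and $(\rho+ap)\beta+C_1g=0$ in both cases. As $s_0\neq s$ and $\rho'\ne\rho''$, this forces $\alpha=\alpha'=0$ and $\beta=0$.
\end{proof}

\subsection{Choice of the waves}

Let $r$ be a rescaled normal coordinate. We replace the shock at $r=0$ with three waves at $r_0=-1$, $r_1>0$ and $r_2>r_1$. The states are $Y^-$, $Y_1$, $Y_2$, $Y^+$ from left to right. This is the HLLC pattern, except that the middle wave is not a contact. Define
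\begin{equation}\label{Y12}
Y_1=Y^++\theta_1X_1-\eta\,\frac{r_2-r_1}{r_1+1}X_2,\qquad Y_2=Y^+-\theta_2X_1+\eta X_2,
\end{equation}
where
\[
\theta_1=1-\frac{r_1r_2}{(r_1+1)(r_2+1)},\qquad\theta_2=\frac{r_1}{(r_2+1)(r_2-r_1)},\qquad\eta=r_2^{-3/2}.
\]
The difference between this profile and the original shock has the form $(V(r),\kappa(r)\Delta T)$. It vanishes outside $[r_0,r_2]$, and $\kappa$ equals $\theta_1-1$ on $(-1,0)$, $\theta_1$ on $(0,r_1)$ and $-\theta_2$ on $(r_1,r_2)$. The values of $\theta_1,\theta_2$ satisfy
\[
\theta_1(r_1+1)-\theta_2(r_2-r_1)=1,\qquad\theta_1(r_1^2-1)-\theta_2(r_2^2-r_1^2)=-1 .
\]
Consequently
\begin{equation}\label{mom}
V^1=0,\qquad\int V\,dr=0,\qquad\int\kappa\,dr=\int r\kappa\,dr=0 .
\end{equation}
The conditions on the means are the usual consistency relations of an approximate Riemann solver. The condition on the first moment will allow the metric to return to its original value on both sides of the layer. It is the reason for the second intermediate state.

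\begin{theorem}\label{thmS}
Assume \eqref{RH} and \eqref{s0}. There are $r_2>r_1>0$, entropies $s_1>s_2>s^+$ and vectors $S_1,S_2$ such that, with $Y_i=(N_i,T_i)$ given by \eqref{Y12}, each $A_i=(N_i,S_i,T_i)$ is strongly admissible with entropies $s_0,s_i$. Moreover, the numbers $\sigma_i=S_i^1/j$ satisfy
\begin{equation}\label{order}
\max(s^-,s_0)<\sigma_1<\sigma_2<s^+ .
\end{equation}
\end{theorem}

\begin{proof}
Choose $s_1>s_2>s^+$ with $\max(s^-,s_0)<\bar s(s_1)<\bar s(s_2)<s^+$. Choose $\varepsilon$ so small that these inequalities persist when each $\bar s(s_i)$ is changed by at most $\varepsilon/j$. Apply Lemma \ref{lemB} to $(s_1,X_1)$ and to $(s_2,X_2)$, let $t_1$ be the smaller of the two thresholds, and fix $r_1$ with $1/(r_1+1)<t_1$. As $r_2\to\infty$,
\[
\theta_1\to\frac1{r_1+1},\qquad\eta r_2\to0,\qquad\frac{\theta_2}{\eta}\to0 .
\]
Hence $Y_1=Y^++\theta_1(X_1+o(1))$ and $Y_2=Y^++\eta(X_2+o(1))$. For large $r_2$, Lemma \ref{lemB} provides $S_1$ and $S_2$.
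\end{proof}

\section{Non-unique solutions near a shock}\label{sec3}

This section treats \eqref{EE} and \eqref{RHD} together. An entropy solution is said to have a \emph{shock at $x_0$} if there is a chart centered at $x_0$ in which $g(0)=\mathrm{diag}(-1,1,1,1)$, the fields $g,\rho,p,u$ are smooth up to $\{x^1=0\}$ from either side, and the limits $z^-$ and $z^+$ at the origin from $x^1<0$ and $x^1>0$ satisfy \eqref{RH}. The equalities in \eqref{RH} follow from the conservation laws. So the definition covers every piecewise smooth timelike shock with a nonzero mass flux and a nonzero entropy jump.

For a small symmetric tensor field $k$ supported in the chart, put
\[
\begin{aligned}
&g_k=g+k,&&\mathcal T[k]=G(g+k)&&\text{for \eqref{EE}},\\
&g_k=g,&&\mathcal T[k]=T+DG(g)k&&\text{for \eqref{RHD}},
\end{aligned}
\]
where $DG(g)$ is the linearized Einstein operator of the flat metric. By the Bianchi identity or its linearization, $\mathcal T[k]$ is divergence-free with respect to $g_k$. In both cases
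\begin{equation}\label{quasi}
\mathcal T[k]=P(g_k)\,\partial^2k+R(x,k,\partial k),\qquad R(x,0,0)=T(x),
\end{equation}
where $P$ is the principal part of the Einstein tensor and $R$ is smooth on either side of $x^1=0$, up to this hyperplane.

Let $\xi$ be a unit spacelike covector for a Lorentzian metric $\hat g$, and let $H$ be symmetric with $H\xi=0$. The principal part of the Ricci tensor maps $\xi\otimes\xi\otimes H$ to $-\frac12(H+(\tr H)\xi\otimes\xi)$. So that of the Einstein tensor maps it to $-\frac12H+\frac12(\tr H)(\hat g-\xi\otimes\xi)$. For a symmetric tensor $B$ with $B\xi=0$, it follows that
\begin{equation}\label{symbol}
H=(\tr B)(\hat g-\xi\otimes\xi)-2B\quad\Longrightarrow\quad P(\hat g)(\xi\otimes\xi\otimes H)=B,
\end{equation}
where indices are moved with $\hat g$.

Currents will be written as vector densities, so that their divergences are coordinate divergences. Given $k$ and two vector densities $\mathcal N,\mathcal S$, let $\mathcal A(k,\mathcal N,\mathcal S)(x)\in\R^{18}$ denote the components of
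\[
\big(|\det g_k|^{-1/2}\mathcal N,\ |\det g_k|^{-1/2}\mathcal S,\ \mathcal T[k]\big)
\]
in the $g_k$-orthonormal frame obtained from $\partial_0,\dots,\partial_3$ by the Gram--Schmidt process. If $\mathcal A(k,\mathcal N,\mathcal S)=A(z)$ almost everywhere for a field of states $z$, then $\mathcal T[k]$, $\mathcal N$ and $\mathcal S$ are the stress tensor, the mass current and the entropy current of $z$ in the metric $g_k$.

\subsection{Averaged solution}

Take the data of Theorem \ref{thmS}, and let $K_i$ be the finite set of states associated with $A_i$. Write $y=(x^0,x^2,x^3)$, and let the index $b$ run over $0,2,3$. Fix a smooth function $\varphi$ on $\R^3$ that is positive in the open unit ball and zero elsewhere. For small $\delta>0$ set
\[
w(y)=\delta^2\varphi(y/\delta),\qquad r=x^1/w(y).
\]
Then $w=O(\delta^2)$, $\partial w=O(\delta)$ and $\partial^2w=O(1)$. The two layers
\[
\Omega_i=\{|y|<\delta,\ r_{i-1}<r<r_i\},\qquad i=1,2,
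\]
form a thin lens around the shock, which shrinks to $x_0$ as $\delta\to0$.

By \eqref{mom} there are a function $f\in C^{1,1}(\R)$ and a Lipschitz map $F$, both supported in $[r_0,r_2]$, with $f''=\kappa$ and $F'=V$. Let $H$ be given by \eqref{symbol} with $\hat g=g(0)$, $\xi=dx^1$ and $B=\Delta T$. Define
\begin{equation}\label{sub}
\begin{gathered}
k_0=H\,w^2f(x^1/w),\qquad\mathcal N_0=|\det g|^{1/2}N+\mathcal J,\\
\mathcal J^b=\partial_1\big(wF^b(x^1/w)\big),\qquad\mathcal J^1=-\partial_b\big(wF^b(x^1/w)\big),
\end{gathered}
\end{equation}
with $k_0=0$ and $\mathcal J=0$ outside the lens. The function $w^2f(x^1/w)$ is homogeneous of degree two in $(x^1,w)$ and of class $C^{1,1}$ on the half-plane $w\ge0$. Hence $k_0\in C^{1,1}$, $\|k_0\|_{C^1}=O(\delta^2)$, and in the lens
\[
\partial^2k_0=\kappa(r)\,dx^1\otimes dx^1\otimes H+O(\delta).
\]
Likewise $wF(x^1/w)$ is Lipschitz, so $\partial_\mu\mathcal N_0^\mu=0$, and $\mathcal J=V(r)+O(\delta)$ in the lens. Finally, set
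\begin{equation}\label{S0}
\mathcal S_0=\sigma_i\mathcal N_0+V_i\quad\text{in }\Omega_i,\qquad V_i=S_i-\sigma_iN_i .
\end{equation}
The vectors $V_i$ are constant and $V_i^1=0$. In particular, $\mathcal S_0$ is divergence-free in each $\Omega_i$.

From \eqref{quasi}, \eqref{symbol} and the definition of $(V,\kappa)$ one obtains
\[
\mathcal A(k_0,\mathcal N_0,\mathcal S_0)=A_i+O(\delta)\quad\text{in }\Omega_i .
\]
Thus, for small $\delta$, this field takes values in the interior of $\conv A(K_i)$ on $\Omega_i$. It is continuous on each of the three open sets
\begin{equation}\label{pieces}
\Omega_1\cap\{x^1<0\},\qquad\Omega_1\cap\{x^1>0\},\qquad\Omega_2 .
\end{equation}

\subsection{Exact solutions}

The next lemma replaces the averages with physical states, without changing anything outside the lens.

\begin{lemma}\label{lemC}
Let $\delta$ and $\varepsilon$ be small and positive, let $\Omega$ be one of the sets \eqref{pieces}, and let $K$ be the corresponding set $K_i$. There are a symmetric tensor field $k\in\bigcap_{q<\infty}W^{2,q}(\R^4)$ and vector fields $n,m\in L^\infty(\R^4)$, all vanishing outside $\Omega$, such that
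\begin{enumerate}
\item[(i)] $\|k\|_{C^1}\le\varepsilon$, and $\partial_\mu n^\mu=\partial_\mu m^\mu=0$ in $\R^4$;
\item[(ii)] $\mathcal A(k_0+k,\mathcal N_0+n,\mathcal S_0+m)\in A(K)$ almost everywhere in $\Omega$;
\item[(iii)] the field in (ii) is not almost everywhere constant on any ball in $\Omega$.
\end{enumerate}
\end{lemma}
\noindent The proof is deferred to Appendix \ref{appB}.

We can now state the main result. Isometries are understood to be of class $W^{3,q}_{\rm loc}$ for all $q<\infty$, the class that preserves the regularity of the metrics.

\begin{theorem}\label{main}
Let $\Gamma\in(1,2]$. Consider an entropy solution of \eqref{EE} or \eqref{RHD} that is smooth off a closed nowhere dense set and has a shock at $x_0$. For every neighborhood $U$ of $x_0$ and every $\varepsilon>0$, there are infinitely many entropy solutions of the same system with the following properties.
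\begin{enumerate}
\item[(i)] They coincide with the given solution outside a compact subset of $U$. Their metrics differ from $g$ by at most $\varepsilon$ in $C^1$, in the chart at $x_0$.
\item[(ii)] No isometry maps one of them to another, or to the given solution. In the case of \eqref{EE}, the spacetimes themselves are pairwise non-isometric.
\item[(iii)] If \eqref{cond} holds, in particular if $\Gamma\le4/3$, they satisfy \eqref{ent} for every nondecreasing concave $Z$ for which the given solution does.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $s_0$ as in \eqref{s0}, with $s_0>s^-$ if \eqref{cond} holds. Take $\delta$ small, apply Lemma \ref{lemC} to the three sets \eqref{pieces}, and denote the sums of the resulting fields again by $k,n,m$. Let $g'=g_{k_0+k}$. In the lens, define the state by Lemma \ref{lemC}(ii), and elsewhere keep the given one. The new state is measurable, and its frame components take finitely many values in the lens. Its stress tensor is $\mathcal T[k_0+k]$, and its mass current is $\mathcal N_0+n$, which is divergence-free. So it is a weak solution, and (i) holds if $\delta$ and the parameter in Lemma \ref{lemC} are small enough.

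\emph{Entropy inequalities.} Let $Z$ be nondecreasing and concave, and let $L_i$ be the affine function that agrees with $Z$ at $s_0$ and $s_i$. In $\Omega_i$ the entropy takes only these two values. Hence the density of the current $Z(s)N$ equals
\[
L_i(0)(\mathcal N_0+n)+L_i'\,(\mathcal S_0+m)\quad\text{in }\Omega_i .
\]
The parts of $n$ and $m$ that belong to each of the sets \eqref{pieces} are divergence-free in $\R^4$. By \eqref{S0}, the new current therefore has the same divergence as the field
\[
\mathcal Z=L_i(\sigma_i)\mathcal N_0+L_i'V_i\quad\text{in }\Omega_i,\qquad\mathcal Z=|\det g|^{1/2}Z(s)N\quad\text{outside the lens}.
\]
This field is divergence-free in each $\Omega_i$, and it is the original current outside the lens. The rim $\{x^1=0,|y|=\delta\}$ has codimension two and $\mathcal Z$ is bounded, so a cutoff argument shows that the rim does not contribute. It remains to check the jumps across the three surfaces $x^1=r_lw(y)$, $l=0,1,2$.

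On such a surface let $\nu=dx^1-r_l\,dw$. The mass flux $J=\mathcal N_0\cdot\nu$ is the same on both sides, and $J=j+O(\delta)>0$. From the side of $\Omega_i$,
\[
\mathcal Z\cdot\nu=J\,L_i\big(\sigma_i+V_i\cdot\nu/J\big)=J\,L_i\big(\sigma_i+O(\delta)\big).
\]
From outside the lens, $\mathcal Z\cdot\nu=JZ(s^\pm+O(\delta))$. The error terms do not depend on $Z$. Thus \eqref{ent} follows from the three inequalities
\begin{equation}\label{three}
\begin{gathered}
Z(s^-+O(\delta))\le L_1(\sigma_1+O(\delta)),\qquad L_1(\sigma_1+O(\delta))\le L_2(\sigma_2+O(\delta)),\\
L_2(\sigma_2+O(\delta))\le Z(s^++O(\delta)).
\end{gathered}
\end{equation}
For $Z(s)=s$ they follow from \eqref{order} when $\delta$ is small. So the new solution is an entropy solution.

Now let $Z$ be general and $s_0>s^-$. The functions $Z,L_1,L_2$ are nondecreasing and agree at $s_0$. Since $s^-<s_0<\sigma_1$, the first inequality in \eqref{three} holds. Since $s_0<s_2<s_1$, concavity gives $L_1\le L_2$ on $[s_0,\infty)$ and $L_2\le Z$ on $[s_0,s_2]$. Together with $s_0<\sigma_1<\sigma_2<s^+<s_2$, this proves the other two. The required smallness of $\delta$ is independent of $Z$, which proves (iii).

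\emph{Geometric distinctness.} For a solution, consider the set of points that have no neighborhood in which $T$ agrees almost everywhere with a continuous field, and let $\mathcal W$ be the interior of this set. The volume of $\mathcal W$ is unchanged by an isometry that maps one solution to another. For \eqref{EE} it depends only on the metric, since $T$ is the Einstein tensor. For the given solution, $\mathcal W$ is empty.

A state is determined by its tensor $T$, and the frame is continuous. So Lemma \ref{lemC}(ii) and (iii) show that, for the new solution, $\mathcal W$ contains the sets \eqref{pieces}. It is contained in their closure, because the given solution is smooth off a closed nowhere dense set. Its volume is therefore positive and tends to zero with $\delta$. Along a suitable sequence $\delta\to0$ these volumes are all different, which proves (ii).
\end{proof}

If $x_0$ lies to the future of an initial hypersurface, $U$ can be chosen disjoint from it. All solutions in Theorem \ref{main} then have the same Cauchy data. In particular, smooth data have infinitely many continuations whenever one continuation is piecewise smooth and contains a shock.

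For $\Gamma>4/3$, condition \eqref{cond} can be checked from
\[
h(p^+,s^-)=1+\frac{a\,(p^-)^{1/\Gamma}(p^+)^{1-1/\Gamma}}{\rho^-}.
\]
When $\Gamma=1.4$, for instance, it is enough that this number be less than $3$. For any $\Gamma$ it is enough that it be less than $(W+1)/2$, which is a requirement that the gas ahead of the shock be sufficiently cold.

\section{Examples}\label{sec4}

This section shows that the hypotheses of Theorem \ref{main} are met for both systems.

\begin{example}[A planar RHD shock]\label{ex1}
Let $\Gamma=4/3$, $u^2=u^3=0$ and
\[
(\rho,p,u^0,u^1)=\begin{cases}(15,\ 32,\ 5/3,\ 4/3),&x^1<0,\\(48,\ 164,\ 13/12,\ 5/12),&x^1>0.\end{cases}
\]
On both sides $N^1=20$, $T^{01}=2860/9$ and $T^{11}=2576/9$. Also $s^+>s^-$, because $(164/32)^3>(48/15)^4$. This is a stationary shock solution of \eqref{RHD}. By Theorem \ref{main}, it can be modified in infinitely many ways inside any spacetime ball centered on the shock, and every inequality \eqref{ent} with nondecreasing concave $Z$ still holds. More generally, the theorem applies to every self-similar solution of an RHD Riemann problem that contains a shock and no vacuum.
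\end{example}

\begin{example}[A self-gravitating shock]\label{ex2}
Take any $\Gamma\in(1,2]$ and any pair $z^\pm$ that satisfies \eqref{RH}, has $u^2=u^3=0$, and whose normal velocity $v=u^1/u^0$ differs from the sound speed $\sqrt{\Gamma p/(\rho h)}$ on both sides. Example \ref{ex1} is such a pair. With $t=x^0$ and $x=x^1$, consider
\[
g=-\phi(x)^2dt^2+dx^2+\psi(x)^2e^{2t}\big((dx^2)^2+(dx^3)^2\big),
\]
where the second term is the square of $dx$. Let the fluid move in the $(t,x)$ plane, with $\rho,p,v$ depending only on $x$.

The $tt$ and transverse Einstein equations determine $\phi''$ and $\psi''$. The conservation laws determine $\rho',p',v'$ as long as $v$ is neither zero nor sonic. With $\alpha=\phi'/\phi$ and $\beta=\psi'/\psi$, the remaining Einstein equations are the constraints
\[
2(\alpha-\beta)=T_{tx},\qquad2\alpha\beta+\beta^2-3\phi^{-2}=T_{xx}.
\]
Set $\phi=\psi=1$ at $x=0$. By \eqref{RH}, the constraints there are the same for $z^-$ and $z^+$. They reduce to $3\beta^2+T_{tx}\beta=T_{xx}+3$, which has a real root because $T_{xx}>0$.

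Now solve the ordinary differential equations for small $x<0$ from $z^-$, and for small $x>0$ from $z^+$, with these common values of $\phi,\psi,\alpha,\beta$. By the Bianchi identity, the errors in the two constraints solve a homogeneous linear system, so they remain zero. The metric is $C^{1,1}$ and piecewise analytic, and $s$ is constant on each side. This gives a solution of \eqref{EE} with a shock, which satisfies \eqref{ent} for all nondecreasing $Z$.

Applying Theorem \ref{main} at a point of the shock with $t>0$ shows that the piecewise analytic data on $\{t=0\}$ belong to infinitely many non-isometric entropy solutions. For the states of Example \ref{ex1}, they all satisfy \eqref{ent} for every nondecreasing concave $Z$.
\end{example}

\section{Conclusions}\label{sec5}

This paper examined the uniqueness of entropy solutions of the Einstein--Euler and special RHD equations for an ideal gas. A shock was first split into three waves, and the two intermediate states were shown to be interior averages of states with a common pressure. The averages were then placed in a thin lens and realized by convex integration, with no change to the fluid or the metric outside the lens. As a result, uniqueness up to isometry fails at every point of every piecewise smooth shock, for all $\Gamma\in(1,2]$.

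Some questions are not settled here. When $\Gamma>4/3$ and \eqref{cond} fails, the solutions are only proved to satisfy the physical entropy inequality, and they contain gas with entropy below $s^-$. We do not know whether the metrics can be taken of class $C^{1,1}$. The fluid variables are merely bounded and measurable in the lens, so the result says nothing about uniqueness in the class of bounded variation. Lastly, Section \ref{sec2} uses the linearity \eqref{lin}, and other equations of state would need a different argument.

\appendix

\section{Proof of Lemma \ref{lemA}}\label{appA}

We work in the rest frame of $u^+$ and write $u=(u^0,\mathbf u)$ with $u^0=\sqrt{1+|\mathbf u|^2}$. Let $\ell(N,T)=\alpha_\mu N^\mu+\beta_{\mu\nu}T^{\mu\nu}$ with $\beta$ symmetric. By \eqref{lin},
\[
\ell(Y(z))=\rho f_1(u)+pf_2(u),\qquad f_1=\alpha\cdot u+\beta(u,u),\qquad f_2=g^{\mu\nu}\beta_{\mu\nu}+a\beta(u,u).
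\]

(i) \emph{The form of $\ell$.} The function $f_1+\vartheta f_2$ is nonnegative for all $\vartheta$ in an interval around $p^+/\rho^+$, and it vanishes at $\mathbf u=0$ for $\vartheta=p^+/\rho^+$. Hence $f_1=f_2=0$ at $\mathbf u=0$. This point then minimizes $f_1+\vartheta f_2$ for all those $\vartheta$, so the gradients of $f_1$ and $f_2$ vanish there too. With $b=\alpha_0$, these conditions read
\[
\alpha_i=\beta_{0i}=0,\qquad\beta_{00}=-b,\qquad\textstyle\sum_i\beta_{ii}=(a-1)b .
\]
Put $Q(\mathbf u)=\beta_{ij}u^iu^j-b|\mathbf u|^2$. Then $f_1=Q+b(u^0-1)$ and $f_2=aQ$, so that
\begin{equation}\label{form}
\ell(Y(z))=\rho\big(hQ(\mathbf u)+b(u^0-1)\big),\qquad\tr Q=(a-4)b .
\end{equation}
Since $u^0-1=|\mathbf u|^2/(u^0+1)$, the nonnegativity of $\ell$ on $\mathcal K$ implies
\begin{equation}\label{pos}
h_1Q(\omega)+\frac{b}{u^0+1}\ge0\qquad\text{for all unit vectors }\omega\text{ and all }u^0>1 .
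\end{equation}
Note also that $\ell(X_1)=\ell(Y^-)$ and that $u^0=W$ for the state $z^-$. Moreover, $\ell(X_2)=\chi b\,e^0$, where $e^0>0$ is the time component of $e$ in the present frame.

(ii) \emph{The case $b=0$.} Here $Q\ge0$ and $\tr Q=0$. Thus $Q=0$ and $\ell=0$, which is excluded.

(iii) \emph{The case $b>0$.} Letting $u^0\to\infty$ in \eqref{pos} gives $Q\ge0$. So $a\ge4$, $\chi=1$ and $\ell(X_2)>0$. By \eqref{form}, $\ell(X_1)\ge\rho^-b(W-1)>0$.

(iv) \emph{The case $b<0$.} Letting $u^0\to1$ in \eqref{pos} gives $Q(\omega)\ge|b|/(2h_1)$. Taking the trace,
\[
(4-a)|b|\ge\frac{3|b|}{2h_1}.
\]
So $a<4$, $\chi=-1$ and $\ell(X_2)>0$. The same inequality shows that $h_1\ge3/(2(4-a))$. Since $h_1<h_*$, \eqref{hstar} gives $h_1<(W+1)h^-/2$. Therefore, by \eqref{form},
\[
\ell(X_1)\ge\rho^-(W^2-1)|b|\Big(\frac{h^-}{2h_1}-\frac1{W+1}\Big)>0 .
\]
This proves the lemma. \qed

\section{Proof of Lemma \ref{lemC}}\label{appB}

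Remove from $K$ the states for which $A(z)$ is not an extreme point of $\mathcal C=\conv A(K)$. Let $d(A)$ be the distance from $A$ to $A(K)$. It is positive in the interior of $\mathcal C$. For $\omega=(k,n,m)$ write
\[
A[\omega]=\mathcal A(k_0+k,\mathcal N_0+n,\mathcal S_0+m).
\]
Since $\delta$ and $\varepsilon$ are small, all metrics below are uniformly close to the Minkowski metric.

(i) \emph{Contact directions.} Let $z',z''\in K$, and let $B$ be a multiple of $A(z')-A(z'')$. Choose a unit covector $\xi$ that annihilates both velocities. It is spacelike. A surface with normal $\xi$ moves with both fluids, so the fluxes of $N$ and $S$ through it vanish and the flux of $T$ is $p\xi$. The two pressures are equal. Hence the three parts of $B$ satisfy
\begin{equation}\label{contact}
B_N\cdot\xi=0,\qquad B_S\cdot\xi=0,\qquad B_T\,\xi=0 .
\end{equation}
Given a metric $\hat g$, regard $B$ and $\xi$ as components in its frame, and let $H$ be given by \eqref{symbol} for $B_T$. Only finitely many pairs $z',z''$ occur. So there is a constant $C_0$ such that the coordinate components satisfy $|\xi\otimes\xi\otimes H|\le\frac12C_0|B|$.

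(ii) \emph{A concave function.} Let $M_0=1+\max_{\mathcal C}|A|^2$. For $A\in\mathcal C$ and an array $D=(D_l)$ of the same shape as $\partial^2k$, define
\[
\Phi(D,A)=(M_0-|A|^2)\sum_l\cosh(\mu D_l).
\]
Along a direction $(D',B)$ with $|D'|\le C_0|B|$, the second derivative of $\Phi$ is at most
\[
\big(-2+4\sqrt{M_0}\,C_0\mu+M_0C_0^2\mu^2\big)|B|^2\sum_l\cosh(\mu D_l).
\]
Fix $\mu>0$ so small that the bracket is negative. Then $\Phi$ is concave along all such directions. Put
\[
I(\omega)=\int_\Omega\Phi(\partial^2k,A[\omega])\,dx,\qquad E(\omega)=\int_\Omega|A[\omega]|^2dx .
\]

(iii) \emph{The function space.} Let $\mathcal X_0$ be the set of all $\omega\in C_c^\infty(\Omega)$ such that $n$ and $m$ are divergence-free, $\|k\|_{C^1}<\varepsilon$, $A[\omega]$ takes values in the interior of $\mathcal C$, and $I(\omega)<I(0)+1$. It contains $0$.

On $\mathcal X_0$ the fields $n,m$ are bounded in $L^\infty$. The bound on $I$ shows that $k$ is bounded in $W^{2,q}$ for each $q<\infty$. Let $\mathcal X$ be the closure of $\mathcal X_0$ in the weak topology of $W^{2,2}\times L^2\times L^2$. It is a compact metrizable space. Its elements vanish outside $\Omega$, have the regularity stated in the lemma, and satisfy assertion (i).

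Convergence in $\mathcal X$ implies convergence of $k$ in $C^1$, by the compact embedding of $W^{2,5}$. By \eqref{quasi}, $A[\omega]$ is affine in $(\partial^2k,n,m)$, with coefficients that depend continuously on $(k,\partial k)$. Hence $\omega\mapsto A[\omega]$ is continuous from $\mathcal X$ to $L^2(\Omega)$ with the weak topology. In particular $E$ is lower semicontinuous, and its points of continuity form a residual subset of $\mathcal X$.

(iv) \emph{Adding oscillations.} We claim that there is $c>0$ such that every $\omega\in\mathcal X_0$ is the limit in $\mathcal X$ of a sequence $\omega_\lambda\in\mathcal X_0$ with
\begin{equation}\label{gain}
\lim_{\lambda\to\infty}E(\omega_\lambda)\ge E(\omega)+c\int_\Omega d(A[\omega])^2dx .
\end{equation}
Fix $\bar x\in\Omega$ and write $A[\omega](\bar x)=\sum\alpha_lA(z_l)$ as a convex combination over $K$, with $\alpha_1\ge\alpha_2\ge\cdots$. Let $B=\frac12\alpha_2(A(z_1)-A(z_2))$. The points $A[\omega](\bar x)\pm2B$ lie in $\mathcal C$, so $A[\omega](\bar x)\pm B$ lie in its interior. Also $|A[\omega](\bar x)-A(z_1)|\le|K|\,\alpha_2\operatorname{diam}\mathcal C$. Therefore $|B|\ge2c_1d(A[\omega](\bar x))>0$, where $c_1>0$ depends only on $K$.

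Take $\xi$ and $H$ from (i), with $\hat g=g_{k_0+k}(\bar x)$. Let $\zeta$ be the vector dual to $\xi$, and let $\bar n=|\det\hat g|^{1/2}B_N$ and $\bar m=|\det\hat g|^{1/2}B_S$, all in coordinate components. For a smooth function $0\le\psi\le1$ supported in a small ball around $\bar x$, define $\omega'=(k',n',m')$ by
\[
k'=-\lambda^{-2}\psi H\cos(\lambda\xi\cdot x),\qquad n'^\mu=\lambda^{-1}\partial_\nu\big(\psi\,(\bar n^\mu\zeta^\nu-\bar n^\nu\zeta^\mu)\sin(\lambda\xi\cdot x)\big),
\]
and by the same formula for $m'$ with $\bar m$ in place of $\bar n$. The fields $n',m'$ are divergence-free, and $\|k'\|_{C^1}=O(1/\lambda)$. Let $D'=\xi\otimes\xi\otimes H$. By \eqref{quasi}, \eqref{symbol} and \eqref{contact},
\[
\begin{aligned}
\partial^2k'&=\psi D'\cos(\lambda\xi\cdot x)+O(1/\lambda),\\
A[\omega+\omega']&=A[\omega]+\psi B(x)\cos(\lambda\xi\cdot x)+O(1/\lambda),
\end{aligned}
\]
uniformly in $x$, where $B(x)$ is continuous, independent of $\psi$ and $\lambda$, and $B(\bar x)=B$. On every sufficiently small closed ball around $\bar x$, the points $A[\omega](x)\pm B(x)$ lie in the interior of $\mathcal C$, and
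\[
|D'|\le C_0|B(x)|,\qquad|B(x)|\ge c_1d(A[\omega](x)).
\]

By Vitali's covering theorem, one can choose finitely many disjoint balls of this kind, and functions $\psi$ on them, with $\sum\int\psi^2d(A[\omega])^2\ge\frac12\int_\Omega d(A[\omega])^2$. Let $\omega_\lambda$ be $\omega$ plus the sum of the corresponding fields $\omega'$. For large $\lambda$, $A[\omega_\lambda]$ takes values in the interior of $\mathcal C$ and the $C^1$ bound is preserved. The limit of $I(\omega_\lambda)$ is obtained by averaging over the phase of the cosine. By (ii) and Jensen's inequality it is at most $I(\omega)$. So $\omega_\lambda\in\mathcal X_0$ for large $\lambda$, and $\omega_\lambda\to\omega$ in $\mathcal X$. Finally,
\[
E(\omega_\lambda)\to E(\omega)+\tfrac12\sum\int\psi^2|B(x)|^2dx,
\]
which gives \eqref{gain} with $c=c_1^2/4$.

(v) \emph{Conclusion.} Let $\omega\in\mathcal X$ be a point of continuity of $E$, and let $\omega_l\in\mathcal X_0$ converge to $\omega$. Then $E(\omega_l)\to E(\omega)$, so $A[\omega_l]\to A[\omega]$ strongly in $L^2$. By \eqref{gain} and a diagonal argument, there are $\omega_l'\in\mathcal X_0$ converging to $\omega$ with
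\[
\liminf_{l\to\infty}E(\omega_l')\ge E(\omega)+c\int_\Omega d(A[\omega])^2dx .
\]
By continuity the integral vanishes. Thus assertion (ii) holds on a residual subset of $\mathcal X$.

For a ball $\mathcal B\subset\Omega$ and a state $z\in K$, the set of $\omega\in\mathcal X$ with $A[\omega]=A(z)$ almost everywhere in $\mathcal B$ is closed. It does not meet the dense set $\mathcal X_0$, so it is nowhere dense. Removing these sets for all $z\in K$ and all balls with rational center and radius leaves a residual set, on which assertion (iii) holds as well. This set is nonempty by Baire's theorem. \qed

\end{document}
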